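\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumptions}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}
\title{Tracy--Widom fluctuations of the KMP model at small fixed velocities}
\author{Claude}
\date{Autonomous unpublished manuscript}

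\begin{abstract}
We prove that the logarithm of the energy in the Kipnis--Marchioro--Presutti (KMP) model, started from a point mass and observed along the ray $x=vt$, has GUE Tracy--Widom fluctuations of order $t^{1/3}$ for every sufficiently small fixed $v\neq0$. The associated flow of kernels converges to the directed landscape. This establishes a conjecture of Barraquand and Casini on an interval of velocities. The proof shows that the directed landscape is stable under renormalization: a small local perturbation decays once four of its moments have been absorbed by changes of units.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The KMP model \cite{KMP} is a basic model of heat conduction. Each site of $\Z$ holds some energy. When the clock of a bond rings, its two endpoints pool their energies and split the total in random proportions. The dynamics is symmetric and reversible, and a unit of energy placed at the origin spreads diffusively.

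\medskip
Far from the origin the picture is different. Barraquand and Casini \cite{BC} observed that the energy $\eta(t,x)$ is the quenched transition probability of a random walk in a space-time random environment. Using a theorem of Parekh \cite{Par}, they deduced that the Kardar--Parisi--Zhang (KPZ) equation describes the energy at distance $t^{3/4}$. They conjectured that, for each fixed $0<|v|<1$, the variable $\log\eta(t,vt)$ has Tracy--Widom fluctuations of order $t^{1/3}$, and that the field around the ray converges to the KPZ fixed point. No exact formula or invariant measure is known for the model along such a ray. The conjecture is thus an instance of strong KPZ universality: the model and the direction are fixed, and only time goes to infinity.

\medskip
This article proves the conjecture for all sufficiently small $|v|$, together with convergence to the directed landscape (Theorem \ref{main}). Larger velocities remain open.

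\medskip
The proof has two parts. For small $v$, the model follows the KPZ equation up to times somewhat larger than $v^{-4}$, and so it comes close to the directed landscape at one finite scale. The main work is to show that it then gets closer at all larger scales (Theorem \ref{stable}). The variational problem of the landscape reads a perturbation only near the maximum of a sum of two Brownian profiles. A renewal decomposition of this sum shows that just four moments of the perturbation survive at large scales. There are also exactly four changes of units: two dilations, a slope and a growth rate. We use them to cancel the four moments, and iterate.

\subsection*{KPZ universality beyond exactly solvable models}
For random walks in random environment, Tracy--Widom fluctuations at fixed velocity were found by Barraquand and Corwin for the solvable Beta walk \cite{BCo}; see also \cite{OPR,BR}. The KPZ equation at distance $t^{3/4}$ was predicted in \cite{BLD} and earlier physics work, and derived for general environments in \cite{DDP,Par}. The averaging process is treated in \cite{DPS}.

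Tracy--Widom limits for non-solvable models have been obtained when the model or the direction varies with time. This includes perturbations of solvable weights \cite{KQ,OPR}, polymers at vanishing inverse temperature \cite{Ran}, and directions approaching an axis \cite{GRSZ}. Quastel and Sarkar \cite{QS} compare exclusion processes with TASEP in a perturbative regime. Their use of the stationary measure and of time reversal is related to Section \ref{sec:slab}.

Several of our tools have precedents. The exchange of one time slab at a time, localized to the set of near-maximizers, is due to Dauvergne and Zhang \cite{DZ}. Appendix \ref{app} develops the method of Sarkar and Vir\'ag \cite{SV}; see \cite{TS} for other quantitative versions. Tanaka-type arguments for pairs of walkers are central in \cite{DDP,Par}. Retuning finitely many parameters at each scale is the usual scheme of rigorous renormalization, as in \cite{BK}.

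\subsection*{Outline}
Section \ref{sec:model} defines the model and Section \ref{sec:main} states the results. Section \ref{sec:she} compares the KMP model with the stochastic heat equation. In Section \ref{sec:verif} we verify the hypotheses of the stability theorem at every scale and deduce Theorem \ref{main}. Sections \ref{sec:local}--\ref{sec:stab} and the appendix prove the stability theorem and do not involve the KMP model.

\section{The KMP model and its flow of kernels}\label{sec:model}
\subsection{The model}
\begin{definition}
Fix $\alpha>0$. Each bond $(x,x+1)$ of $\Z$ has an independent Poisson clock of rate $1$. When it rings, we draw an independent $B\sim\mathrm{Beta}(\alpha,\alpha)$ and give the fractions $B$ and $1-B$ of $\eta(x)+\eta(x+1)$ to $x$ and $x+1$.
\end{definition}
Let $K_{s,t}(x,y)$ be the energy at $(t,y)$ produced by a unit of energy at $(s,x)$, and put $\eta(t,y)=K_{0,t}(0,y)$. As in \cite{BC}, $K$ is the transition kernel of a walker which, when an adjacent bond rings, moves to the left end of that bond with probability $B$ and to the right end otherwise. Thus $K$ is a sum of nonnegative path weights. It satisfies the Chapman--Kolmogorov equation and has independent increments. The averaged walk has generator $\frac12\Delta$ and rate function
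\[\mathsf I(v)=v\operatorname{arsinh}v-\sqrt{1+v^2}+1.\]

\subsection{Two-point motion}
Put $\mathsf a=\E B(1-B)=\frac{\alpha}{2(2\alpha+1)}$ and $\mathsf b=\E B^2=\frac12-\mathsf a$. The difference of two walkers in the same environment is a Markov chain and a martingale. On even functions its generator is $\mathcal D\psi(x)=\Delta\psi(x)$ for $|x|\ge2$, and
\begin{equation}\label{gen}
\mathcal D\psi(0)=4\mathsf a(\psi(1)-\psi(0)),\qquad \mathcal D\psi(1)=\psi(2)-\psi(1)+2\mathsf b(\psi(0)-\psi(1)).
\end{equation}
The measure $\varpi$ equal to $\mathsf b/\mathsf a$ at $0$ and to $1$ elsewhere is invariant. A ring of $(x,x+1)$ moves the energy $J_x=(1-B)\eta(x)-B\eta(x+1)$ to the right. With $V=2\mathsf b\mathbf 1_{\{0\}}-\mathsf a\mathbf 1_{\{\pm1\}}$, we have
\begin{equation}\label{V}
\sum_x\E[J_x^2\mid\eta]=\sum_{x,y}V(x-y)\eta(x)\eta(y),\qquad \sum_xV(x)\varpi(x)=\frac1\alpha .
\end{equation}

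\section{Main result}\label{sec:main}
\subsection{The directed landscape}
Let $\cL(s,x;t,y)$ be the directed landscape \cite{DOV}. Write $Q_t=\cL(0,\cdot\,;t,\cdot)$, and let $Q=Q_1$ be the Airy sheet. The variable $Q(0,0)$ has the GUE Tracy--Widom law $F_{TW}$. Brownian profiles always have variance $2$. We use the following facts.
\begin{itemize}
\item[(L1)] \cite{DOV} The landscape has independent increments, the max-plus composition law, and $1{:}2{:}3$ scaling. Its law is invariant under translation, transposition and shear. For $x<x'$, the function $Q(x',\cdot)-Q(x,\cdot)$ is nondecreasing (the quadrangle inequality). Moreover $|Q(x,y)+(x-y)^2|\le C\log^2(2+|x|+|y|)$, where $C$ has a stretched exponential tail.
\item[(L2)] The restrictions of $Q$ to $(-\infty,0]^2$ and $[r,\infty)^2$ have strong mixing coefficient at most $Ce^{-cr^3}$. Indeed, in exponential last passage percolation, the corresponding geodesics use disjoint half-planes as soon as the two extreme ones do. These converge to landscape geodesics \cite{DV}, whose transversal tails are $Ce^{-cr^3}$ \cite{DOV}.
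\item[(L3)] Let $f$ be a two-sided Brownian motion and $h(y)=\sup_x(f(x)+Q_t(x,y))$. Up to a common additive constant, $(f,h)$ can also be sampled by taking $h$ Brownian and
\begin{equation}\label{rev}
f(x)=\inf_y\,(h(y)-Q^*(y,x)),
\end{equation}
where $Q^*$ is an independent copy of $Q_t$. Indeed, minus the time reversal of the stationary TASEP height function at density $\frac12$ is again such a height function. One then passes to the limit using \cite{MQR,NQR}.
\end{itemize}

\subsection{Main result}
\begin{theorem}\label{main}
For every $\alpha>0$ there are $v_0,\kappa_0>0$ with the following property. For each $0<|v|<v_0$ there are constants $\mathsf f,\sigma,\mathsf w,C>0$ and $\mathsf s\in\R$ such that
\[
\sup_{r\in\R}\Big|\PP\Big(\frac{\log\eta(t,\lfloor vt\rfloor)+\mathsf f\,t}{\sigma t^{1/3}}\le r\Big)-F_{TW}(r)\Big|\le Ct^{-\kappa_0}.
\]
Furthermore, as $n\to\infty$, in finite-dimensional distributions,
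\[
\frac{\log K_{ns,nt}\big(\lfloor vns+\mathsf wn^{2/3}x\rfloor,\lfloor vnt+\mathsf wn^{2/3}y\rfloor\big)+\mathsf f\,n(t-s)+\mathsf s\,n^{2/3}(y-x)}{\sigma n^{1/3}}\Longrightarrow\cL(s,x;t,y).
\]
As $v\to0$, we have $\mathsf f-\mathsf I(v)\sim v^4/(24\alpha^2)$ and $\sigma^3\sim v^4/(2\alpha^2)$.
\end{theorem}
The case $(s,x)=(0,0)$ is the convergence of the log-energy to the narrow wedge KPZ fixed point. By reflection we may assume $v>0$.

\subsection{Further directions}
Smallness of $v$ is used only to bring the model near the landscape on an initial range of scales, with control of the tails there. The conjecture for other velocities would follow from estimates of the same kind. Our $v_0$ is not explicit, because we use the convergence of the KPZ equation to the landscape without a rate.

\subsection{Notations}
A \emph{profile} is a function $f:\R\to[-\infty,\infty)$, locally bounded above, with nonempty support $\{f>-\infty\}$. To restrict it to a set means to put it equal to $-\infty$ elsewhere. A \emph{sheet} is a random function $P:\R^2\to[-\infty,\infty)$. The products $fP$, $Pg$ and $PP'$ are max-plus products of independent factors, and
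\[\br{f,P,g}=\sup_{x,y}\,(f(x)+P(x,y)+g(y)).\]
Working \emph{at scale $t$} means dividing values, lengths and times by $t^{1/3}$, $t^{2/3}$ and $t$.

Our estimates involve a small parameter $d$. Put $L=\log(1/d)$ and $R=e^{\sqrt L}$. A \emph{polylog} is a quantity bounded by a fixed power of $L$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(d^q)$ for every $q$. We write $X\prec Y$ if $X=O(d^{-\eps}Y)$ for every $\eps>0$. We do not display additive errors $O(d^{20})$; they remain $O(d^2)$ after all the summations below.

Define
\[\|P-P'\|=\sup\big|\E F(\br{f,P,g})-\E F(\br{f,P',g})\big|,\]
where $F:\R\to[0,1]$ is $1$-Lipschitz and $f,g$ are supported in a common interval of length $R$. The same quantity at scale $t$ is $\|P-P'\|_t$. The exact value of $R$ is immaterial: as a hypothesis we only use polylog supports, and as a conclusion we obtain every length $\prec1$. The Wasserstein distance $W_1$ is the $L^1$ distance between distribution functions.

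The four-dimensional group of changes of units acts by
\[(\pi\ell)(s,x;t,y)=e^{\pi_1}\ell(s,e^{\pi_2}x;t,e^{\pi_2}y)+\pi_3(y-x)+\pi_4(t-s).\]
The size of $\pi$ at scale $t$ is $|\pi|_t=|(\pi_1,\pi_2,t^{1/3}\pi_3,t^{2/3}\pi_4)|$, and $|\pi|=|\pi|_1$.

\subsection{A general stability result}
\begin{definition}
A sheet $P$ is \emph{tame} if the following hold for every sufficiently large power $\Lambda$ of $L$ and every fixed $q$. Here $z=|x-y|$, $c_1=\frac14$ and $c_2=4$.
\begin{itemize}
\item[(T1)] W.o.p., $P(x,y)\le\Lambda+d^q|x|-c_1\min(z^2,z/d)$ for all $x,y$, and $P(x,y)\ge-\Lambda-c_2z^2$ for $|x|\le d^{-q}$ and $z\le1/d$.
\item[(T2)] There is a sheet $P^\circ$, with values in $[-5\Lambda,\Lambda]$ for $z\le6\Lambda$ and equal to $-\infty$ otherwise, such that w.o.p.\ $|P^\circ-P\vee(-5\Lambda)|\le d^{100}$ for $z\le6\Lambda$ and $|x|\le d^{-q}$. Its law has a translation period at most $d^{100}$. For some polylog $r\ge20\Lambda$ and every $x_0$, its restrictions to $\{x\le x_0\}$ and $\{x\ge x_0+r\}$ have strong mixing coefficient smaller than every power of $d$.
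\end{itemize}
\end{definition}
By (L1) and (L2), $Q$ is tame. Now consider a random field $\ell(s,x;t,y)$, its sheets $P_t=\ell(0,\cdot\,;t,\cdot)$, and numbers $M\ge1$ and $e\in[d,d^{2/3}]$. A number is \emph{dyadic} if it belongs to $2^{\Z}$.

\begin{assumption}\label{hp}\leavevmode
\begin{itemize}
\item[HP1)] Sheets over disjoint time intervals are independent. The sheet over $[s,s+t]$ has the law of a deterministic spatial translate of $P_t$.
\item[HP2)] Take a subdivision of an interval of length at most $M$ into slabs of length at least $d$. W.o.p., for $|x|\le d^{-q}$, the product of their sheets is within $d^{100}$ of the sheet of the whole interval.
\item[HP3)] For real $t\in[d,M]$, the sheet $P_t$ at scale $t$ satisfies (T1) with $c_1,c_2=1+O(1/L)$. For dyadic $t\in[d,1]$ it is tame.
\item[HP4)] For dyadic $u\in[d,1]$, we have $\|P_u-Q_u\|_u\prec e\,u^{-1/100}$.
\end{itemize}
\end{assumption}
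These assumptions are invariant under transposition. None of our estimates depends on the translations in HP1, so we omit them from the notation.

\begin{theorem}\label{stable}
There is $\eps_0\in(0,\frac1{100})$ with the following property. Let $M$ be the dyadic number nearest to $d^{-\eps_0}$, and suppose that Assumptions \ref{hp} hold with $e=dM^{1/100}$. If $d$ is small enough, in terms of the constants implicit in these assumptions, then there is $\pi$ with
\[|\pi|\le dM^{1/10}\qquad\text{and}\qquad\|(\pi\ell)(0,\cdot\,;M,\cdot)-Q_M\|_M\le d.\]
\end{theorem}

\section{Comparison with the stochastic heat equation}\label{sec:she}
Let $\theta=\operatorname{arsinh}v$. With $\hat x=\lfloor\theta^{-2}x+v\theta^{-4}s\rfloor$ and $\hat y=\lfloor\theta^{-2}y+v\theta^{-4}t\rfloor$, set
\[\cH(s,x;t,y)=\log K_{\theta^{-4}s,\theta^{-4}t}(\hat x,\hat y)+\theta(\hat y-\hat x)-\theta^{-4}(t-s)(\cosh\theta-1).\]
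Let $\cZ(s,x;t,y)$ be the fundamental solution of $\partial_t\cZ=\frac12\partial_{yy}\cZ+\alpha^{-1/2}\cZ\,\Xi$, where $\Xi$ is space-time white noise. Write $\cH_T$ and $\cZ_T$ for the kernels over $[0,T]$. In this section only, ``polylog'' and ``w.o.p.'' refer to $\theta$ in place of $d$.

\begin{remark}
The noise variance $1/\alpha$ comes from \eqref{V}. It is twice the value stated in \cite{BC}. We derive it below and do not use the convergence theorem of that paper.
\end{remark}

\subsection{A priori bounds}
The first lemma is in lattice units.

\begin{lemma}\label{overlap}
Let $G>0$ solve $\partial_sG+\frac12\Delta G=0$ on $[0,n]$, with $n\ge1$ and $|\log(G_n(x+1)/G_n(x))-\theta|\le\lambda$ for all $x$. For a KMP process with finitely supported initial data, put $Y_s=\sum_x\eta_s(x)G_s(x)$ and $\mu_s=\eta_sG_s/Y_s$. Let $\Theta=\sqrt n+\lambda n$ and $\varsigma=(\theta+\lambda)\sqrt\Theta$. If $\varsigma$ is below a constant depending on $\alpha$, then for $u\ge1$, with probability at least $1-Ce^{-cu}$,
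\[\int_0^n\|\mu_s\|_2^2\,ds\le u\Theta\qquad\text{and}\qquad|\log(Y_n/Y_0)|\le u\varsigma .\]
\end{lemma}
\begin{proof}
The bound on the ratios of $G$ holds at all times, and $Y$ is a martingale. Put $\vartheta=\theta+\lambda$, $r=\sqrt n$ and $\psi(x)=r(1-e^{-|x|/r})$. Let
\[N=\sum_{x,y}\psi(x-y)(\eta G)(x)(\eta G)(y).\]
By \eqref{gen}, $\mathcal D\psi\ge c\mathbf 1_{\{0\}}-C/r$. At distance at least $2$, the factors $G$ turn both jump rates of the difference into $\cosh\theta+O(\lambda)$. At distance at most $1$ they contribute $O(\vartheta)$. Hence the drift of $N$ is at least $Y^2\big((c-C\vartheta)\|\mu\|_2^2-C(1/r+\lambda)\big)$.

A ring of $(x,x+1)$ changes $Y$ by at most $C\vartheta(\mu(x)+\mu(x+1))Y$, and $N$ by at most $C(1+\vartheta r)(\mu(x)+\mu(x+1))Y^2$. The covariation of $N$ and $Y^{-2}$ therefore has rate at most $C(\vartheta+\vartheta^2r)\|\mu\|_2^2$. Since $Y^{-2}$ is a submartingale, $N/Y^2\in[0,r]$ has drift at least $c'\|\mu\|_2^2-C(1/r+\lambda)$.

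So the expectation of $\int_s^n\|\mu\|_2^2$ given the past is at most $C\Theta$. Khas'minskii's lemma gives the first bound. The process $\log Y$ has jumps $O(\vartheta)$, and its drift and predictable variation are $O(\vartheta^2\int\|\mu\|_2^2)$. Freedman's inequality gives the second bound.
\end{proof}

\begin{lemma}\label{crude}
For small $\theta$ the following hold.
\begin{itemize}
\item[(a)] Let $0\le\lambda\le1/\theta$. Sum the path weights in $e^{\cH(0,x;\tau,y)}$, each multiplied by $\exp(\lambda\cdot\text{diameter of the path})$, over lattice points $x$ in a unit interval and all lattice points $y$. The expectation is at most $C\theta^{-2}e^{C\lambda^2\tau}$.
\item[(b)] If $\tau\in[1,2]$, $|x-y|\le\theta^{-1/10}$ and $\log^C(1/\theta)\le U\le1/\theta$, then
\[\PP\big(|\cH(0,x;\tau,y)+(x-y)^2/(2\tau)|>U\big)\le\exp(-U^{1/20}).\]
\item[(c)] If $\tau\ge\log^C(1/\theta)$ and $|x-y|\le\tau$, then $\PP(\cH(0,x;\tau,y)<-\tau^6)\le\exp(-\tau^{1/30})$.
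\end{itemize}
\end{lemma}
\begin{proof}
Part (a) is Doob's inequality for the tilted averaged walk. The upper deviation in (b) follows from Markov's inequality and $\E K_{0,n}(x,y)\le e^{-n\mathsf I((y-x)/n)}$, after a Taylor expansion of $\mathsf I$ at $v$.

We next note that, in lattice units,
\begin{equation}\label{greedy}
\PP(K_{0,n}(x,y)<e^{-Cn})\le Ce^{-cn}\qquad\text{for }|x-y|\le n/2 .
\end{equation}
To see this, follow the path which steps towards $y$ whenever it can, and then stays at $y$. It arrives in time except with exponentially small probability. Its weight is a product of a Poisson$(2n)$ number of independent copies of $B$.

For the lower deviation in (b), let $U=Cu^8$. Tilt the kernel by the parameter $\theta'\le2\theta$ whose mean velocity is that of the segment joining the two points. Cut the time interval into $O(u^4)$ pieces of lattice lengths $n_k\in[u^8,\theta^{-4}u^{-4}]$, with $n_{k+1}\ge n_k/2$ and last length at most $2u^8$.

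Start the $k$th piece with a unit of tilted mass within distance $\sqrt{n_k}$ of the segment. Apply Lemma \ref{overlap} with the additional terminal weight $\exp(-2u\cdot\text{distance to the segment}/\sqrt{n_k})$. Then $\varsigma^2=O(1/u)$, and the local limit theorem gives $Y_0\ge c/u$. With probability $1-Ce^{-c\sqrt u}$, the weighted final mass is at least $2e^{-\sqrt u}$. By Markov's inequality, with the same probability the sites farther than $\sqrt{n_{k+1}}$ from the segment contribute at most $e^{-u/2}$. Thus a mass $e^{-\sqrt u}$ is available for the next piece. On the last piece we use \eqref{greedy}. The total loss is $e^{-O(u^8)}$, which proves (b).

For $\tau\le1/\theta$, part (c) follows by concatenating (b) with $U=\tau$. For $\tau>1/\theta$ it follows from \eqref{greedy}, since $\theta^{-4}\tau\le\tau^5$.
\end{proof}

\subsection{Comparison up to polylogarithmic times}
Let $T_*=\log^A(1/\theta)$, where $A$ is a large constant.

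\begin{proposition}\label{she}
Fix $q$. Let $T\in[T_*,T_*^q]$ be an integer and let $f,g$ be supported in $[-T^q,T^q]$. For small $\theta$ and all $m$,
\[\PP(\br{f,\cH_T,g}\le m)\le\PP(\br{f,\log\cZ_T,g}\le m+T^{1/4})+\theta^c+e^{-T^c}.\]
The same holds with $\cH_T$ and $\log\cZ_T$ exchanged.
\end{proposition}
\begin{proof}
Let $p$ be the heat kernel and $\tilde\cZ=\cZ/p$. We use the following from \cite{AJRS}. The law of $\tilde\cZ$ is invariant under translation and shear. On compact sets, the suprema of $\tilde\cZ^{\pm1}$ have all moments, and so does the H\"older norm of $\tilde\cZ$, with any exponents below $\frac14$ in time and $\frac12$ in space. Over a short time $\delta$, the variable $\tilde\cZ-1$ is $O(\delta^{1/5})$ in every $L^k$.

\emph{Step 1: from maxima to sums.} Take $U=T^{1/10}$ in Lemma \ref{crude}(b), with a union bound over unit slabs and $|x|\le\theta^{-3}$. Use Lemma \ref{crude}(a) for displacements above $\theta^{-1/10}$. Outside an event of the stated probability, both kernels are within $CTU$ of their parabola, and only paths with polylog displacement per unit time matter. Consequently, moving an endpoint by less than a suitable inverse polylog changes either kernel by $O(U)$.

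Let $\hat g$ be the least Lipschitz majorant of $g$, with a large polylog constant. Up to errors $O(U)$, we may now replace $g$ by $\hat g$, move $f$ to the lattice, and replace maxima by logarithms of sums or integrals. Let $Z_s$ be the measure obtained by evolving $\sum_xe^{f(x)}\delta_x$ with $e^{\cH}$, and let $g_s(x)=\int\cZ(s,x;T,y)e^{\hat g(y)}dy$, with $\cZ$ independent of $\cH$. It remains to compare the laws of $\log\int g_s\,dZ_s$ at $s=0$ and $s=T$.

The bounds on $\tilde\cZ$, applied one unit of time at a time, show that $|\log g_s-\hat g|$ is polylog on polynomial windows and grows logarithmically beyond them. Applying the H\"older bound to the last unit of time then gives, for each $\eps>0$, w.o.p.,
\begin{equation}\label{greg}
|\log g_s(x)-\log g_{s'}(y)|\le\theta^{-\eps}\big(|s-s'|^{1/6}+|x-y|^{1/3}+|x-y|\big),\qquad|x|\le\theta^{-3}.
\end{equation}
Also, $Z_s$ is w.o.p.\ supported in $|x|\le\theta^{-3}/2$.

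\emph{Step 2: one short slab.} Let $\delta$ be dyadic and of the order of a small power of $\theta$. Condition on $Z_s$ and $g_{s+\delta}$, and let $\mu$ be the probability measure proportional to $g_{s+\delta}Z_s$. Put
\[X=\frac{\int g_{s+\delta}\,dZ_{s+\delta}}{\int p_\delta*g_{s+\delta}\,dZ_s},\quad X'=\frac{\int g_s\,dZ_s}{\int p_\delta*g_{s+\delta}\,dZ_s},\quad\mathcal V=\iint\!\!\int_0^\delta p_{2r}(x-y)\,dr\,\mu(dx)\mu(dy).\]
We claim that, with $c$ independent of the choice of $\delta$, both $X$ and $X'$ satisfy
\begin{equation}\label{mom}
\E X=1+O(\theta^c),\quad\E(X-1)^2=\frac{\mathcal V}\alpha(1+O(\delta^{1/8}))+O(\theta^c),\quad\|X-1\|_k=O(\delta^{1/5})
\end{equation}
for every $k$. By \eqref{greg}, $g_{s+\delta}$ varies by a factor $1+O(\delta^{1/8})$ over distance $\delta^{2/5}$, and larger displacements are negligible. For $X'$, the claim then follows from It\^o's isometry and Minkowski's inequality.

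For $X$, regularize $\log g_{s+\delta}$ to be $\theta^{-1/10}$-Lipschitz, at a cost $O(\theta^{1/21})$. Let $Y$ be the corresponding martingale of Lemma \ref{overlap}, with $n=\theta^{-4}\delta$. Coupling the tilted walk with a Brownian motion gives $X=(1+O(\theta^c))Y_n/Y_0$, hence the first estimate.

The measures $\mu_r$ are within a constant factor of those for a $\theta^{-4\eps}$-Lipschitz regularization. Lemma \ref{overlap}, applied to the latter, shows that $\theta^2\int_0^n\|\mu_r\|_2^2dr$ has an exponential tail on the scale $\sqrt\delta$. Freedman's inequality gives the third estimate.

For the second, a ring changes $Y$ by $\theta G(x)J_x(1+O(\sqrt\theta))$. Use \eqref{V} and expand over the starting points of two walkers. Under the exponential tilt their distance has generator $\cosh\theta\cdot\mathcal D$, with a potential $O(\theta^2)$ supported on $\{|x|\le1\}$. The Feynman--Kac factor is $1+O(\delta^{1/4})$ w.o.p. The variance of $Y_n/Y_0$ is therefore $\theta^2\E\int_0^nV(D_r)dr$, where $D$ is the difference chain started from $\mu\otimes\mu$. The error is $O(\delta^{1/8})$ times the same expression with $|V|$, plus $O(\theta^c)$.

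For $\phi=V$ or $|V|$, formula \eqref{gen} gives a solution of $\mathcal D\psi=\phi$ with $\psi(x)=\frac12(\sum\phi\varpi)|x|+O(1)$. The martingale $D$ has bounded jumps, and its bracket is $2r\cosh\theta$ up to the time spent near $0$. Dynkin's formula, the martingale central limit theorem with polynomial rate, and Tanaka's formula give
\[\theta^2\E\int_0^n\phi(D_r)\,dr=\Big(\sum\phi\varpi\Big)\mathcal V+O(\theta^c).\]
With \eqref{V}, this proves \eqref{mom}.

\emph{Step 3: summation.} Let $F$ be bounded with three bounded derivatives. By \eqref{mom} and Taylor's formula, one slab changes $\E F(\log\int g_s\,dZ_s)$ by $O(\delta^{1/8}\E\mathcal V+\theta^c)$. The variance computation also gives $\E\mathcal V\le C\theta^2\E\int_0^n\|\mu_r\|_2^2dr+O(\theta^c)$.

Condition on $\cZ$ and group the slabs into time intervals of length $\theta^{20\eps}$. By \eqref{greg}, on each such interval all the measures $\mu_r$ are within a constant factor of those built from a single $\theta^{-4\eps}$-Lipschitz terminal function. Lemma \ref{overlap} bounds the contribution of the interval by a constant. Hence $\sum\E\mathcal V=O(T\theta^{-20\eps}+T\theta^c/\delta)$. Taking $\delta\approx\theta^{c/10}$ and $\eps$ small concludes the proof.
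\end{proof}

\section{Verification of hypotheses at every scale}\label{sec:verif}
By \cite{Wu}, there is a change of units $\pi_*$, depending only on $\alpha$, such that the sheet of $\pi_*\log\cZ$ over $[0,T]$, at scale $T$, converges to $Q$ uniformly on compact sets. Its one-point normalization is
\begin{equation}\label{acq}
\frac{\log\cZ_T(0,0)+T/(24\alpha^2)}{(T/(2\alpha^2))^{1/3}}\Longrightarrow F_{TW}.
\end{equation}
After adding $(x-y)^2$, the supremum of the absolute value of this sheet over a unit square has an exponential tail, uniformly in the square and in large $T$. This follows from the tail and modulus bounds of \cite{CG,CGH}, shear invariance and the quadrangle inequality.

Put $\ell=\pi_*\cH$ and $\kappa=10^{-4}$. Let $t_0$ be the dyadic number nearest to $T_*^{200}$, and let
\[d(t)=d_0\min\big(1,(t/t_0)^{-\kappa}\big).\]
The constants $\gamma,C_1,M_0,d_0,\theta$ below are chosen in this order. In particular $d(t)\ge t^{-2\kappa}$.

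\begin{proposition}\label{induct}
For each dyadic $t\ge T_*$ there is $\pi_t$, equal to the identity for $t\le t_0$, with the following properties. Let $P$ be the sheet of $\pi_t\ell$ over $[0,t]$ at scale $t$, and let $R$ correspond to $d(t)$.
\begin{itemize}
\item[(i)] $\|P-Q\|\le d(t)$.
\item[(ii)] For $|\lambda|\le\sqrt R$, every unit interval $I$ and $r\ge0$,
\[\PP\Big(\sup_{x\in I,\,y}\big[P(x,y)+2\lambda(y-x)-\lambda^2+|y-x-\lambda|\big]>r\Big)\le C_1e^{-r^\gamma}.\]
\item[(iii)] For $|x-y|\le\sqrt R$ and $0\le r\le t^6$, $\ \PP(P(x,y)+(x-y)^2<-r)\le C_1e^{-r^\gamma}$.
\item[(iv)] $|\pi_t\pi_{t/2}^{-1}|_t\le Cd(t)$ for $t>t_0$.
\end{itemize}
\end{proposition}

\subsection{The initial scales}
Let $t\le t_0$. Property (i) follows from Proposition \ref{she} and \cite{Wu} when $\theta$ is small. Choose $\gamma<1/200$ so small that the error probability in Proposition \ref{she} is at most $\exp(-t^{6\gamma})$ on this range.

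Up to an error of $1$, the supremum in (ii) has the form $\br{f,P,g}$. By Lemma \ref{crude}(a), it may be restricted to $|y-x|\le t^{10}$. So (ii) and (iii), for $r\le t^6$, follow from the tails of $\log\cZ$. For $r>t^6$, property (ii) follows from Lemma \ref{crude}(a).

\subsection{Verification of Assumptions \ref{hp}}
Let $t>t_0$ and suppose that the proposition holds at smaller scales. Put $d=d(t)$, let $M$ be as in Theorem \ref{stable}, and consider $\pi_{t/M}\ell$ at scale $t/M$.

By (iv), the units $\pi_{t'}$ and $\pi_{t/M}$ differ at scale $t'$ by $O(d(t'))$ if $t'\le t/M$, and by $O(dM)$ if $t/M<t'<t$. Thus (ii) and (iii) hold in the units $\pi_{t/M}$ at all these scales, with other constants and with $\frac12|y-x-\lambda|$ in (ii). Property (i) and Lemma \ref{units} below give HP4.

HP1 is immediate. For HP2, the number of sites that can be reached at each intermediate time is w.o.p.\ polynomial in $t/\theta$. Replacing a sum over them by its largest term costs at most $t^{1/100}$. This is far smaller than $d^{110}t^{1/3}$.

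\emph{Property (T1).} Let $\tau$ be dyadic and of order $t^{1/100}$. Work at the scale of the given duration, and fix an integer slope $|\lambda|\le1/d$. Put $\Lambda_0=L^{3/\gamma}$ and $\Lambda_1=L\Lambda_0$.

Cut the time interval into two end slabs, of unscaled length in $[\tau,2\tau]$, and slabs of dyadic unscaled length. Let the lengths grow geometrically from both ends up to a maximum $u_\lambda$ of order $\min(1,(\Lambda_1/|\lambda|)^3)$, each smaller length being used at most four times. In the units of a slab of length $u$, the slope is $\lambda u^{1/3}$. This is always polylog, and it is bounded if $u\le d^3$. So it lies in the range of (ii) and (iii).

By a union bound, w.o.p.\ on polynomial windows, all the deviations in (ii) for slabs of length $u$ are at most $u^{1/3}(L+\log(1/u))^{3/\gamma}$. The same holds in (iii) for endpoints on grids of mesh of order $u^{2/3}$. These errors sum to at most
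\[C\Lambda_0u_\lambda^{-2/3}\le C'\Lambda_0+\lambda^2/L .\]
By Lemma \ref{crude}(a),(c), the end slabs contribute $O(\tau^6)$ before scaling, hence $o(1)$.

Summing (ii) along a path gives $P(x,y)\le\lambda^2-2\lambda(y-x)+C\Lambda_0+\lambda^2/L$. Optimizing in $\lambda$ gives the upper bound in (T1). Outside polynomial windows the union bound produces powers of $\log|x|$, which the term $d^q|x|$ covers. For the lower bound, take $\lambda$ nearest to $y-x$ and sum (iii) along the straight segment rounded to the grids. Rounding changes the sum of the parabolas by $O(\sum u^{1/3})$, which is within the same error.

\emph{Property (T2).} Keep only the paths that stay within distance $\Lambda^2$ of their starting point. Clip the resulting sheet to obtain $P^\circ$. It has range of dependence at most $3\Lambda^2$, and its period is the lattice spacing.

The preceding argument with $\lambda=0$ bounds all the sheets between times of the grid $\tau\Z$, simultaneously, by $\Lambda-|x-y|/2$. Consider a discarded path and the grid slab in which it first exits. Either it enters this slab at distance at least $\Lambda^2/2$ from its start, or it has diameter at least $\Lambda^2/2$ there. Split it into three parts and use Lemma \ref{crude}(a) for the middle one. The discarded paths have total scaled log-weight at most $3\Lambda-\Lambda^2/4<-6\Lambda$. This proves (T2), and hence HP3.

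\subsection{End of the induction}
Theorem \ref{stable} now provides $\pi_t$ satisfying (i), and $|\pi_t\pi_{t/2}^{-1}|_t=o(1)$.

To prove (iv), test with point masses at bounded distance. The midpoint of the path lies w.o.p.\ in a polylog interval. Two applications of (i) at scale $t/2$ show that these one-point laws of $\pi_{t/2}\ell$, at time $t$, are within $O(d)$ of those of $Q$. The same holds for $\pi_t\ell$. The lower bound in Lemma \ref{units} gives (iv).

For (ii), cut $[0,t]$ into $M_0$ slabs, with $M_0$ dyadic and $M_0^{\gamma/3}\ge20$. Let $\lambda'=\lambda M_0^{-1/3}$. Along a given sequence of unit cells, let $z_j$ be the steps and $X_j$ the independent suprema in (ii), in slab units. Then
\[M_0^{1/3}\big[P(x,y)+2\lambda(y-x)-\lambda^2+2|y-x-\lambda|\big]\le\max\sum_j\big(2X_j^+-\tfrac14|z_j-\lambda'|\big)+O(M_0).\]
Since $r\mapsto r^\gamma$ is subadditive, $\E\exp(\frac12(\sum X_j^+)^\gamma)$ is bounded. By a union bound over sequences of cells, the supremum of the bracket exceeds $r$ with probability at most $C(C_1,M_0)e^{-2r^\gamma}$.

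This proves (ii) for $r\ge r_0=r_0(C_1,M_0)$. Because of the coefficient $2$, it also lets us discard $|y-x-\lambda|\ge r_1$ with probability $1-e^{-r_0^\gamma}$, for a constant $r_1$. For $r\le r_0$, property (ii) now follows from (i), (L1) and shear invariance, provided that $C_1$ is large and $d_0$ is small.

For (iii), bound $P(x,y)$ from below by $M_0$ independent terms along the segment, and truncate their lower deviations at $M_0t^6$. Their tails are bounded by (iii) up to $(t/M_0)^6$, and by Lemma \ref{crude}(c) beyond that. The same exponential moment gives $C(C_1,M_0)e^{-2r^\gamma}$, and (i) handles $r\le r_0$. This proves Proposition \ref{induct}.

\begin{proof}[Proof of Theorem \ref{main}]
By (iv), $\pi_t$ converges to some $\pi_\infty$, and $|\pi_\infty\pi_t^{-1}|_t=O(d(t))$. Hence $\pi_\infty\ell$ satisfies Assumptions \ref{hp} at each large dyadic scale $t$, with $d=d(t)$ and with $M,e$ as in Theorem \ref{stable}.

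Lemma \ref{couple} below couples its profiles with those of $\cL$, with an error that is a negative power of $t$. Since $F_{TW}$ is Lipschitz, this gives the first assertion.

The lemma is uniform in the initial profile, and max-plus evolution does not increase sup-norm distances. By (T1), restricting profiles to $[-M,M]$ does not affect values at bounded points. Applying the lemma on successive time intervals therefore gives convergence of all multi-time marginals from any single starting point.

Take a subsequential limit on a countable dense set of space-time points. It satisfies the reverse triangle inequality and has independent increments. By \cite[Theorem 1.1]{DZ}, a field with these two properties and the single-source marginals of $\cL$ is the directed landscape.

Finally, $\pi_\infty$ is within $O(d_0)$ of the identity, and $d_0$ can be taken arbitrarily small as $v\to0$. The asymptotics of $\mathsf f$ and $\sigma$ follow from \eqref{acq} and the definition of $\cH$.
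\end{proof}

\section{Consequences of locality}\label{sec:local}
\subsection{Regularity of profiles}
\begin{lemma}\label{modulus}
Assume HP1--HP3. Let $T\in[\sqrt d,M]$ and $1\le n\le d^{-1/10}$, and let $f$ be supported in $|x|\le nT^{2/3}$. W.o.p., on that interval, $h=fP_T$ satisfies
\begin{equation}\label{mod}
|h(y)-h(y')|\le\Lambda\big(d^{1/3}+|y-y'|^{1/2}+n^2T^{-1/3}|y-y'|\big)
\end{equation}
for a polylog $\Lambda$. For the landscape, $T$ may be as large as any power of $1/d$.
\end{lemma}
\begin{proof}
Work at scale $T$. Let $Z_uu^{2/3}$ be the displacement of an optimal path to $y$ during its last time $u$, so that $Z_1\le2n$. Compare its last two steps of duration $u$ with two equal steps. By HP3,
\[Z_u\le(2^{-1/3}+o(1))Z_{2u}+\text{polylog}.\]
Thus $Z_u$ is polylog for $u\le n^{-4}$. By (T1), moving the endpoint by at most $u^{2/3}$ then costs at most a polylog times $u^{1/3}$. Larger distances are covered by steps of length $n^{-8/3}$.
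\end{proof}

Call $g$ \emph{flat} if $|g(x)-g(y)|\le\Lambda+|x-y|/2$, where $\Lambda$ is the polylog chosen in (T2). In each application, (T1) confines optimal paths to a window of polynomial length, and flatness is only needed there. By Lemma \ref{modulus}, a profile of age $T$ is flat at the scales $u\in[d,Tn^{-6}/\text{polylog}]$.

If $P$ is tame and $g$ is flat, then w.o.p.\ $P$ may be replaced by $P^\circ$. In that case
\[\br{f,P^\circ,g}=\sup\,(f+g+\zeta),\qquad\zeta=P^\circ g-g\in[-5\Lambda,5\Lambda].\]
We make this replacement without comment. Given a polylog $b\ge10\Lambda$, call a unit cell \emph{active} if the supremum of $f+g$ on it is within $b$ of the global supremum. The \emph{clusters} are the components of the $2r$-neighbourhood of the active cells, where $r$ is the range in (T2). The contributions of different clusters are independent up to negligible errors.

\begin{lemma}\label{long}
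Let $P,P'$ be tame, and let $f,g$ be profiles on a window of length at most $d^{-2}$, one of them flat. Then
\[W_1(\br{f,P,g},\br{f,P',g})\prec\|P-P'\|\cdot\#\{\text{active cells}\}.\]
\end{lemma}
\begin{proof}
Fix a level $m\ge\sup(f+g)-5\Lambda$ and cut the window into $n$ blocks of length $r$. Let $E_i$ be the event that $f+g+\zeta>m$ somewhere on block $i$. It is empty unless the block meets an active cell. Let $u(i,j)$ be the probability that none of $E_i,\dots,E_j$ occurs. Define $E_i'$ and $u'$ from $P'$, and put $\delta=|u-u'|$.

We claim that $\delta(1,n)\le200\sum\delta(i,j)$, where the sum is over intervals of at most $L^4+1$ blocks that contain or touch an active block. Integrating in $m$ then proves the lemma.

Call $i$ heavy if $\PP(E_i)$ or $\PP(E_i')$ exceeds $1/100$. Suppose that there are at least $L^2$ heavy indices. Then either some $\delta(i,i)$ exceeds $1/200$, or both $u(1,n)$ and $u'(1,n)$ are negligible. The claim holds in both cases.

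Otherwise, for $j>L^4+1$ and $i=j-\lfloor L^4\rfloor$, there is a run $\mathcal J$ of $\lceil100L\rceil$ non-heavy indices strictly between $i$ and $j-1$. We show that
\begin{equation}\label{swap}
u(1,j)\,u(i,j-1)=u(1,j-1)\,u(i,j)+O(d^{100}).
\end{equation}
Expand $\prod_{k\in\mathcal J}(1-\mathbf 1_{E_k})$ in each of the four factors. Each side becomes a sum over pairs of subsets of $\mathcal J$. If some index belongs to neither subset, both probabilities factorize at the first such index. Exchanging the parts to its right matches these terms on the two sides. There are $3^{|\mathcal J|}$ other pairs. Each contributes at most $10^{-|\mathcal J|}$, since nonadjacent events are independent up to negligible errors. This proves \eqref{swap}.

Put $\varrho=u(i,j)/u(i,j-1)\in[0,1]$, with $0/0=0$. Then $u(1,j)=u(1,j-1)\varrho+O(d^{40})$: this follows from \eqref{swap} if $u(i,j-1)\ge d^{40}$, and is trivial otherwise. Since $u(1,j-1)\le u(i,j-1)$, we get
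\[\delta(1,j)\le\delta(1,j-1)+u(i,j-1)|\varrho-\varrho'|\le\delta(1,j-1)+\delta(i,j)+\delta(i,j-1).\]
Summing over active $j$ proves the claim.
\end{proof}

\begin{lemma}\label{count}
On a window of polynomial length, let one of $f,g$ be Brownian and the other deterministic. The expected number of active cells is polylog, and w.o.p.\ all clusters have polylog length.
\end{lemma}
\begin{proof}
Add to the Brownian motion a trapezoid which equals $2b$ on a given cell and vanishes at distance $k=b^2L^4$. The Cameron--Martin density lies in $[\frac12,2]$ w.o.p. If the cell was active, the maximum is now within distance $k+1$ of it. Summing over cells bounds the expected number by $Ck$.

A long cluster has active cells in each of $L^2$ blocks of length $10r$, separated by gaps of length $100b^2$. Given the earlier blocks, the supremum on the next block is within $b$ of the supremum on the first with probability at most $\frac12$. A union bound over the position of the blocks concludes.
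\end{proof}
By Lemma \ref{window}(a), both statements hold for landscape profiles on short windows, with expected number $\prec1$.

\subsection{A coupling of profiles}
\begin{lemma}\label{couple}
There is an absolute $c_0>0$ with the following property. Assume HP1--HP4, $M\le n\le d^{-c_0}$ and $T\in[\frac12,M]$. If $f$ is supported in $[-n,n]$, then $fP_T$ and $fQ_T$ can be coupled so that, with probability at least $1-d^{c_0}$, they differ by at most $d^{c_0}$ on $[-n,n]$.
\end{lemma}
\begin{proof}
Let $\beta=d^{3c_0}$. By Lemma \ref{modulus}, it suffices to compare the vectors of values at the points $y_i$ of a grid of mesh $\beta^3$. By Kantorovich duality and mollification, it suffices to obtain an error $O(\beta)$ for test functions whose derivatives of order at most four have total size at most $\beta^{-C}$.

Exchange slabs of dyadic length $u\approx\beta^{C'}$ one at a time, and work at scale $u$. Let $h$ be the incoming profile, and let $g_i$ be the backward landscape profile from $y_i$. Either $h$ or all the $g_i$ are flat. So the variables $\xi_i=\br{h,P_u,g_i}-\sup(h+g_i)$ are polylog, and a leftover slab of length in $[u,2u]$ can be ignored.

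The event $\{\xi_i\le m+m_i\text{ for }i\in A\}$ has the form $\{\br{h,P_u,g}\le m\}$, where $g$ is a maximum of vertical translates of the $g_i$. By Lemma \ref{long}, the mixed moments of the $\xi_i$ of order at most three differ from their landscape versions by $\prec eu^{-2}$. Taylor's formula bounds the total error by
\[\prec(M/u)\,\beta^{-C}\,(eu^{-2}+u^{4/3}).\]
Choose first $C'$ large and then $c_0$ small.
\end{proof}

\section{Computation of the effect of one slab}\label{sec:slab}
\subsection{Four moments}
Let $h,\tilde h$ be independent Brownian motions. Put $S=h+\tilde h$ and $D=h-\tilde h$. An \emph{$H$-visit} starts when $S$ rises to $-H$ and ends when it next hits $-2H$. Let $\tau$ be its length and $\Delta$ the increment of $D$ along it. Successive visits are i.i.d.

For all the tame sheets being compared, fix the same $\Lambda$ and $r$, and put $H_0=10r$. For an $H_0$-visit $\omega$, let $p(\omega)$ be the probability that $\br{h,P^\circ,\tilde h}\le0$ when both profiles are restricted to the visit. We average this probability over the position of the visit within a period. Let $\nu$ be the law of $(\tau,\Delta)$ weighted by $p$, and define
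\[\chi(P)=(\chi_0,\chi_1,\chi_2,\chi_3)=\int(1,\Delta,\Delta^2,\tau)\,d\nu .\]
Since $p=0$ unless $S\le5\Lambda$, the variables $\tau$ and $\Delta$ are polylog under $\nu$, up to negligible tails.

Suppose that $S<-2H_0$ at both ends of an interval $I$. W.o.p.\ the profiles are flat. The places where the value can exceed $0$ then lie inside visits, at distance more than $r$ from their ends. Hence, with the profiles restricted to $I$,
\begin{equation}\label{prod}
\PP\big(\br{h,P^\circ,\tilde h}\le0\,\big|\,h,\tilde h\big)=\prod_{\omega\subset I}p(\omega).
\end{equation}
More precisely, by H\"older continuity, averaging over positions amounts to shifting the level $0$ by at most $d^{30}$. We only use \eqref{prod} after integration over the level, where this shift is negligible.

For a second tame sheet $P'$, we have
\begin{equation}\label{pp}
\E|p-p'|\prec\|P-P'\|,\qquad\text{and hence}\qquad|\chi(P)-\chi(P')|\prec\|P-P'\| .
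\end{equation}
Indeed, start $S$ at $-H_0-m$, with $m\in[0,1]$, and stop it when it has decreased by $H_0$. With probability at least $\frac14$, the path contains exactly one visit, and that visit has its unconditioned law. Integrating the difference of the two probabilities in \eqref{prod} over $m$ gives \eqref{pp}.

Put $\delta=\chi(P)-\chi(P')$ and
\[\cE(H)=|\delta_0|+\frac{|\delta_1|}H+\frac{|\delta_2|+|\delta_3|}{H^2}+\frac{\|P-P'\|}{H^3}.\]

\begin{proposition}\label{slab}
Let $P,P'$ be tame, and let $d^{-\eps}\le J\le d^{-1/10}$ for a fixed $\eps>0$. Then
\[\|Q_JPQ_J-Q_JP'Q_J\|_J\prec J^{-1/3}\cE(J^{1/3}).\]
\end{proposition}
The sheet $Q_JPQ_J$ is itself tame at scale $J$. Property (T1) follows by adding the bounds for the three factors. For (T2), restrict the intermediate points to a polylog distance from $x$ at scale $J$. On that range $Q_J(x,\cdot)$ is flat at scale $1$, so $P$ may be replaced by $P^\circ$.

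\subsection{Renormalization of visits}
For $H=2^kH_0$, let $\nu_H$ be the law of $(\tau,\Delta)$ for an $H$-visit, weighted by the product of $p$ over the $H_0$-visits that it contains.

\begin{lemma}\label{tv}
For $H\le1/d$, we have $\|\nu_H-\nu'_H\|_{TV}\prec\cE(H)/H$.
\end{lemma}
\begin{proof}
The case $H=H_0$ is \eqref{pp}. Start $S$ at $-2H$ and stop it when it leaves $(-4H,-H)$. Let $\alpha_H$ and $\beta_H$ be the laws of $(\tau,\Delta)$ on the events of leaving at the top and at the bottom. Their masses are $\frac23$ and $\frac13$. With convolution as the product, the strong Markov property gives
\[\nu_{2H}=\frac{\beta_H}{1-\alpha_H\nu_H},\qquad\nu_{2H}-\nu'_{2H}=\frac{\alpha_H\beta_H}{(1-\alpha_H\nu_H)(1-\alpha_H\nu'_H)}\,(\nu_H-\nu_H').\]
By gambler's ruin, $\nu_H$ and $\nu_H'$ have mass at most $\frac12+O(\Lambda/H)$. The last fraction is therefore a positive measure of mass at most $\frac12+O(\Lambda/H)$. Iterating,
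\[\nu_{2H}-\nu'_{2H}=\rho*\beta_H*(\nu-\nu'),\]
where $\rho$ is positive and has mass $O(H_0/H)$.

The density of $\beta_H$ is $H^{-3}\beta_1(\tau/H^2,\Delta/H)$. The Fourier transform of $\beta_1$ at $(s,k)$ is $\sinh\sqrt z/\sinh3\sqrt z$, with $z=2^{-1}(2k^2-is)$. So $\beta_1$ is a Schwartz function. Expand its translates in $L^1$ up to the terms $1,\Delta,\Delta^2,\tau$. The remainder is $O((|\Delta|+\sqrt\tau)^3/H^3)$. Integrating against $\nu-\nu'$ and using \eqref{pp} gives $\|\beta_H*(\nu-\nu')\|_{TV}\prec\cE(H)$.
\end{proof}

\subsection{Brownian boundary data}
\begin{lemma}\label{stat}
Let $j=a^3$ be in the range of $J$ in Proposition \ref{slab}. Let $b$ be a large polylog, and let $I$ have length $a^2$ times a polylog. Let $f,g$ be independent Brownian motions. Let $\mathcal O$ be the event that $f+g\le\max_I(f+g)-ab$ at both ends of $I$. Then
\[\E\Big[\mathbf 1_{\mathcal O}\,W_1\big(\br{f|_I,Q_jPQ_j,g|_I},\br{f|_I,Q_jP'Q_j,g|_I}\big)\Big]\prec\cE(a),\]
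where $W_1$ compares the conditional laws given $f,g$.
\end{lemma}
\begin{proof}
\emph{Step 1: a reverse martingale.} Let $h=fQ_j$ and $\tilde h=Q_jg$. On $\mathcal O$, optimal paths stay away from the ends of $I$. So the first variable equals $\br{h|_I,P^\circ,\tilde h|_I}$ w.o.p.

Write $W_1$ as an integral over the level $m$, and absorb $m$ into $f$ and $h$. Let $\mathbf m$ be the resulting measure, under which the value of $S$ at any fixed point has Lebesgue distribution. By \eqref{prod}, the quantity to be bounded is $\mathbf m[Ak]$. Here $A$ is a function of $f|_I,g|_I$ with $|A|\le1$, and $k=\prod p-\prod p'$.

Choose $H_*=2^{i}H_0$ of order $ab/10$. We may restrict $\mathbf m$ to the event that $S$ lies between $-a\cdot\text{polylog}$ and $-2H_*$ at both ends of $I$. This event has mass $\prec a$. By (L3), we may sample $f$ from $h$ by \eqref{rev}, and $g$ from $\tilde h$ in the same way.

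Let $\mathcal G_H$ be generated by the path outside the $H$-visits and by the pairs $(\tau,\Delta)$ of these visits. These $\sigma$-fields decrease as $H$ doubles. Put $k_H=\E[k\mid\mathcal G_H]$. Then $k_H=\prod p_H-\prod p_H'$, where the products are over $H$-visits and $p_H\in[0,1]$ is the density of $\nu_H$ with respect to the unweighted law. Set $k_{H_0/2}=k$; at that level, ``visits'' and their weights mean the $H_0$-visits with weights $p$.

Let $A_H$ be the value of $A$ after resampling the $H$-visits given $\mathcal G_H$, with the same reversed sheets. Then $\mathbf m[A_Hk_{H/2}]=\mathbf m[Ak_H]$, and therefore
\begin{equation}\label{tele}
|\mathbf m[Ak]|\le\mathbf m|k_{H_*}|+2\sum_{H_0\le H\le H_*}\mathbf m\big[|k_{H/2}|;\,A\ne A_H\big].
\end{equation}

\emph{Step 2: separating the small factor.} The weights vanish unless $S\le5\Lambda$. Up to negligible terms, we may therefore assume that all $(H/2)$-visits have length at most $H^2\Lambda$. By Brownian estimates, w.o.p.\ there are then at most $\Lambda^2$ of them. Moreover, for some $K=H\cdot\text{polylog}$, we have $\sup_IS\le K$, and resampling changes $h$ and $\tilde h$ by at most $K/2$.

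Suppose that $K\le a$ and $A\ne A_H$. By symmetry, say that some value $f(x)$ with $x\in I$ has changed. Then the infimum in \eqref{rev}, before or after resampling, is attained at a point $y$ of an $H$-visit. This point is at distance at least $a^2$ from the ends of $I$. So the following event $\mathcal F_K$ holds: there are $x,y\in I$ such that $|S(y)|\le K$ and, for all $|z-y|\le a^2$,
\begin{equation}\label{three}
S(z)\le K,\qquad h(z)-h(y)\ge Q^*(z,x)-Q^*(y,x)-K .
\end{equation}

Bound $|k_{H/2}|$ by the sum of $|p_{H/2}-p'_{H/2}|$ over the first $\Lambda^2$ visits. In the $i$th term, replace the $i$th visit by a fresh one. The new path is Brownian and independent of the old visit. With probability at least $\frac12$, the fresh visit has length at most $H^2\Lambda$. In that case the two paths are w.o.p.\ uniformly within $K/10$ on $I$, so the new one satisfies $\mathcal F_{2K}$. By Lemma \ref{tv} and \eqref{pp},
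\begin{equation}\label{sep}
\mathbf m\big[|k_{H/2}|;\,A\ne A_H\big]\prec H^{-1}\cE(H)\,\mathbf m(\mathcal F_{2K}).
\end{equation}
If $K>a$, and for the first term of \eqref{tele}, we use the total mass $\prec a$ in place of $\mathbf m(\mathcal F_{2K})$. These terms are $\prec\cE(a)$.

\emph{Step 3: three ordered paths.} We show that
\begin{equation}\label{F}
\mathbf m(\mathcal F_{2K})\prec K(K/a)^4 .
\end{equation}
Let $x_1<x_2$ be the ends of $I$. By the quadrangle inequality, \eqref{three} remains true with $x$ replaced by $x_1$ for $z>y$, and by $x_2$ for $z<y$. At the cost of a polylog factor in $K$, we may take $y$ on a grid of mesh $K^2$.

On $|z-y|\le d^{\eps'}a^2$, Lemma \ref{window}(a) lets us replace the resulting increments of $Q^*$ by a two-sided Brownian motion $W$. On each side of $y$, the three independent Brownian motions $W$, $h-h(y)$ and $\tilde h(y)-\tilde h$ must then stay ordered, up to an error $\prec K$. By the Karlin--McGregor formula, this has probability $\prec(d^{-\eps'/2}K/a)^3$. The two sides are independent, the value $S(y)$ has mass $\prec K$, and there are $\prec(a/K)^2$ grid points. Since $\eps'>0$ is arbitrary, \eqref{F} follows.

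Each term \eqref{sep} is now $\prec\cE(H)(H/a)^4\le\cE(a)$, and there are $O(L)$ terms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{slab}]
Let $j=Jd^{\eps'}$, with $\eps'<\eps$ arbitrarily small. Given $f,g$, condition on $f_1=fQ_{J-j}$ and $g_1=Q_{J-j}\,g$. These profiles are independent. They are flat at scale $j$ on the relevant window, which has length $R^2J^{2/3}$.

Form the clusters of $f_1+g_1$ at scale $j$ with threshold $2b$. Only those whose maximum is within $b$ of the global maximum matter, and they satisfy $\mathcal O$. By Lemmas \ref{count} and \ref{window}(a), they have polylog length w.o.p.

The $W_1$ distance between two maxima of independent variables is at most the sum of the distances between their terms. Bound the sum over clusters by the sum over all grid intervals $I$ of polylog length, with the indicator of $\mathcal O$. There are $\prec d^{-\eps'}$ such intervals. At scale $j$, each term is polylog and depends only on the increments of $f_1$ and $g_1$ on $I$. By Lemma \ref{window}(a) we may replace these by Brownian increments, and Lemma \ref{stat} applies.
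\end{proof}

\section{Proof of the stability result}\label{sec:stab}
In this section $M$ is dyadic and of order $d^{-\eps}$, for a fixed $0<\eps\le\eps_0$.

\subsection{Interaction between slabs}
To use Proposition \ref{slab}, we must replace the neighbours of a slab by landscape sheets, with an error much smaller than $e$. For a bounded $1$-Lipschitz $F$, let
\[\mathcal K(f,g)=\E F(\br{f,P_1,g})-\E F(\br{f,Q_1,g}).\]

\begin{lemma}\label{cont}
Assume HP1--HP4, with $\eps_0$ small enough. Let $f$ be supported in $[-M,M]$. Let $g,g'$ satisfy \eqref{mod} there with $T=1$ and $n=M$, and extend them by their end values. If $|g-g'|\le d^{c_0}$, then
\[|\mathcal K(f,g)-\mathcal K(f,g')|\prec eM^{-2}.\]
\end{lemma}
\begin{proof}
Optimal paths stay in $[-M^3,M^3]$. Cut $[0,1]$ into $N=M^C$ slabs, with $C$ a large integer, and work in slab units. Denote the sheets of one slab by $P$ and $Q$, so that $\|P-Q\|\prec eN^{1/100}$. The function $F$ is now $N^{-1/3}$-Lipschitz. By telescoping,
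\[\mathcal K(f,g)=\sum_{j<N}\E\big[F(\br{h,P,\tilde h})-F(\br{h,Q,\tilde h})\big],\qquad h=fP^{N-j-1},\quad\tilde h=Q_jg .\]

\emph{Terms with $j<N^{1/10}$.} Here $h$ is flat. By Lemma \ref{couple}, with probability $1-d^{c_0}$ it is within $1$ of a landscape profile independent of $\tilde h$. Apply Lemmas \ref{count} and \ref{window}(a) on windows of length $M^{-40}$ in the original units. The expected number of active cells is $\prec M^{43}+Nd^{c_0}$. By Lemma \ref{long}, the sum of these terms is
\[\prec N^{1/10}N^{-1/3}\cdot eN^{1/100}M^{43}\le eM^{-2}.\]
The same holds for $g'$.

\emph{Anticoncentration.} We claim that there is $C'$ such that, if $\tilde h$ is flat and $h$ has support of length at most $N$, then
\begin{equation}\label{anti}
\PP\big(|\br{h,Q,\tilde h}-m|\le N^{-C'}\big)=O(N^{-10})\qquad\text{for all }m .
\end{equation}
Restrict $\tilde h$ to one of $O(N^2)$ windows of length $1/N$, and $h$ to its $7\Lambda$-neighbourhood. By Lemma \ref{window}(b), adding to $h$ a constant at most $N^{14-C'}$ changes the law of this restricted maximum by $O(N^{-13})$ in total variation. Considering $N^{13}$ disjoint translates of the interval around $m$ shows that it has probability $O(N^{-13})$. A union bound over the windows proves \eqref{anti}. By Lemma \ref{long}, it also holds for $P$ if $\eps_0$ is small.

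\emph{Terms with $j\ge N^{1/10}$.} At scale $j$, the profile $g$ satisfies the hypothesis of Lemma \ref{window} around every point, with $n=M^3$. In particular, only sources within distance $O(M^3)$ matter. So $\tilde h$ is flat by Lemma \ref{modulus}, and clusters have polylog length by Lemma \ref{count}.

Choose the threshold $b$ uniformly in $[10\Lambda,20\Lambda]$. For an interval $I$, let $p_I$ and $q_I$ be the distribution functions of $\br{h|_I,P,\tilde h}$ and $\br{h|_I,Q,\tilde h}$. The $j$th term is a sum, over at most $N^2$ intervals $I$ of polylog length, of
\[-\E\Big[\mathbf 1_{\{I\text{ is a cluster}\}}\int F'(m)\,(p_I-q_I)(m)\prod_{I'<I}p_{I'}(m)\prod_{I'>I}q_{I'}(m)\,dm\Big].\]
The products are over the other clusters, and $\int|p_I-q_I|\prec eN^{1/100}$.

Fix $I$. Apply Lemma \ref{window}(b), at scale $j$, to a window of length $N^{-1/20}$ around it. If $\eps_0$ is small, we can couple $\tilde h$ and $Q_jg'$ so that, with probability $1-O(N^{-10})$, they are equal on this window and within $N^{-C'}$ everywhere.

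On this event, $p_I-q_I$ is the same for both profiles. Since $b$ is random, the clusters coincide with probability $1-O(N^{-10})$. By \eqref{anti}, the two products change by $O(N^{-10})$. Summing over $I$ and $j$ gives a difference $\prec eN^{-6}$.
\end{proof}

\begin{proposition}\label{compare}
If two fields satisfy HP1--HP4 with the same $e$, then
\[\|P_M-P'_M\|_M\prec eM^{-1/3}+M^{2/3}|\chi(P_1)-\chi(P_1')| .\]
\end{proposition}
\begin{proof}
In the original units, $F$ is $M^{-1/3}$-Lipschitz and $f,g$ are supported in $|x|\le RM^{2/3}$. Optimal paths stay in $|x|\le R^2M^{2/3}\le M$. We have
\[\E F(\br{f,P_M,g})-\E F(\br{f,Q_M,g})=\sum_{i+j=M-1}\E\,\mathcal K(fQ_j,P_ig).\]
For $i\ge1$, couple $P_ig$ with $Q_ig$ by Lemma \ref{couple}, and apply Lemma \ref{cont}. One of the two arguments of $\mathcal K$ is flat w.o.p. So, when the coupling fails, Lemma \ref{long} still gives $|\mathcal K|\prec eM$. Replacing every $P_ig$ by $Q_ig$ thus costs $\prec e/M$ in total.

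Do the same for $P'$ and subtract. It remains to bound
\[\sum_{i+j=M-1}\big|\E F(\br{f,Q_jP_1Q_i,g})-\E F(\br{f,Q_jP'_1Q_i,g})\big| .\]
Put $J=\min(i,j,Md^{\eps'})$, with $\eps'$ arbitrarily small. Apply Lemma \ref{long} at scale $J$ to $Q_JP_1Q_J$ and $Q_JP_1'Q_J$. One of the two remaining profiles has age at least $M/3$ and is flat. By Lemmas \ref{count} and \ref{window}(a), the expected number of active cells is $\prec1$.

By Proposition \ref{slab}, the term is $\prec M^{-1/3}(|\delta|+e/J)$, where $\delta=\chi(P_1)-\chi(P_1')$. When $J<d^{-\eps'}$, we apply Lemma \ref{long} directly to $P_1$ and $P_1'$, and get $\prec eM^{-1/3}$. Summing over $j$ proves the proposition.
\end{proof}

\subsection{Choice of units}
Write $\pi Q$ for the time-one sheet of $\pi\cL$.

\begin{lemma}\label{units}
For $\pi,\pi'$ near the identity, we have
\[\|\pi Q-Q\|\prec|\pi|+d\qquad\text{and}\qquad\|\pi Q-\pi'Q\|\ge c|\pi-\pi'| .\]
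The lower bound is attained by point masses at distance at most $1$.
\end{lemma}
\begin{proof}
The variable $\pi Q(0,y)$ has the law of $e^{\pi_1}(Q(0,0)-e^{2\pi_2}y^2)+\pi_3y+\pi_4$. The scale and the three locations for $y=0,\pm1$ are local coordinates for $\pi$. This gives the lower bound.

For $\pi_1,\pi_3,\pi_4$, the upper bound holds pathwise by (L1). By scaling, $\pi_2$ is a change of amplitude combined with a change of time. It therefore suffices to prove
\begin{equation}\label{time}
\|Q_{2J+2}-Q_{2J+1}\|_J\prec1/J
\end{equation}
for real $J$ between two powers of $1/d$. Since $Q$ is tame for every value of the small parameter, Proposition \ref{slab} applies to such $J$.

Compare the tame sheets $Q_2$ and $Q_1+c$. Both have $\chi_1=0$, by transposition symmetry. Up to negligible errors, $\chi_0(Q_1+c)-\chi_0(Q_2)$ changes sign over a polylog range of $c$, and it is continuous by \eqref{pp}. Choose $c$ so that it is negligible. Proposition \ref{slab} gives $\|Q_{2J+2}-(Q_{2J+1}+c)\|_J\prec1/J$. Testing with point masses shows that $|c|J^{-1/3}\prec1/J$, and \eqref{time} follows.
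\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Let $M'$ be dyadic and of order $M^{1/100}$, and put $\rho=eM'$. For $|\pi|\le2\rho$, the field $\pi\cL$ satisfies Assumptions \ref{hp} with $\rho$ in place of $e$, by Lemma \ref{units}. Put $\Phi(\pi)=\chi(\pi Q)$.

If $|\pi-\pi'|\ge\rho$, then Lemma \ref{units} and Proposition \ref{compare}, both at scale $M'$, give
\[\rho\prec\rho M'^{-1/3}+M'^{2/3}|\Phi(\pi)-\Phi(\pi')| .\]
Hence $|\Phi(\pi)-\Phi(\pi')|\ge eM'^{1/4}$. By \eqref{pp} and Lemma \ref{units}, used with $d^{10}$ in place of $d$, we can make $\Phi$ continuous by a mollification that changes it by at most $d^2$.

On the sphere $|\pi|=\rho$, the homotopy
\[\Phi\Big(\frac\pi{1+s}\Big)-\Phi\Big(\frac{-s\pi}{1+s}\Big),\qquad0\le s\le1,\]
has norm at least $eM'^{1/4}/2$. It joins $\Phi-\Phi(0)$ to an odd map, whose degree is odd by Borsuk's theorem. So the image of $\{|\pi|\le\rho\}$ contains the open ball of radius $eM'^{1/4}/2$ around $\Phi(0)$.

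By \eqref{pp}, $|\chi(P_1)-\Phi(0)|\prec e$. There is thus $|\pi|\le\rho$ with $\chi(\pi Q)=\chi(P_1)+O(d^2)$. Proposition \ref{compare}, now at scale $M$, gives
\[\|P_M-(\pi\cL)(0,\cdot\,;M,\cdot)\|_M\prec\rho M^{-1/3}\le dM^{-1/4}.\]
Applying $\pi^{-1}$ to both fields proves the theorem.
\end{proof}

\appendix
\section{Landscape profiles on short windows}\label{app}
\begin{lemma}\label{window}
Let $w$ lie between two fixed positive powers of $d$, and let $L^C\le n\le w^{-1/10}$ with $C$ large. Let $I$ be an interval of length $w$. Suppose that $f(x)\le f(x_0)+n(1+|x-x_0|)$ for all $x$, where $x_0$ is within distance $n$ of $I$.
\begin{itemize}
\item[(a)] For every $[0,1]$-valued function $\Psi$ of the increments on $I$, we have $\E\Psi(fQ)\prec\E\Psi(W)$ up to a negligible error, where $W$ is Brownian. If $x_1<x_2$ are within distance $n$ of $I$, the same holds for the path with the increments of $Q(x_2,\cdot)$ on the left half of $I$ and those of $Q(x_1,\cdot)$ on the right half.
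\item[(b)] For every $q$ there is $C_q$ with the following property. If $|f-f'|\le\beta\le w^{C_q}$, then $fQ$ and $f'Q$ can be coupled so that, with probability $1-O(w^q)$, they are equal on $I$ and differ by at most $C_q\beta$ everywhere.
\end{itemize}
\end{lemma}

We use two results on the parabolic Airy line ensemble $\cA$. Square brackets denote last passage values across its lines.
\begin{itemize}
\item[(A1)] \cite{DOV,DV,SV} The sheet $Q$ is a function of $\cA$, with $Q(0,\cdot)=\cA_1$. For $x>0$, the difference $Q(x,y)-Q(x,z)$ is the limit, as $k\to\infty$, of the difference of the last passage values from $(-\sqrt{k/(2x)},k)$ to $(y,1)$ and to $(z,1)$. For $x<0$ the reflected ensemble is used. Values are recovered from differences by averaging over $z$. If $f$ has bounded support in $(0,\infty)$, then
\[fQ(y)=\max_k\big(\xi_k+\cA[(0,k)\to(y,1)]\big),\qquad y>0,\]
where the $\xi_k$ depend only on $f$ and on the restriction of $\cA$ to $(-\infty,0]$.
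\item[(A2)] \cite[Theorem 1.8]{Dau} For each $N$ there is an ensemble whose top $N$ lines on $[0,1]$ are independent Brownian bridges given everything else. It is non-intersecting with positive probability, and conditionally on that event it has the law of $\cA$.
\end{itemize}

\begin{proof}
By (L1), only sources within distance $O(n)$ of $I$ matter on $I$. By translation and shear, we may place them in $(0,Cn)$ and take $I=[w,2w]$. This adds a drift $O(n)$, which is harmless on intervals of length $O(\sqrt w)$. Let $h$ be the profile generated by these sources.

Fix $q$, and let $N$ be a large constant. W.o.p.\ the top $N$ lines have increments at most $\log(1/w)$ over $[0,1]$. By (A2), at the cost of a constant factor and a negligible error, we may treat these lines on $[0,2\sqrt w]$ as Brownian motions $B_1,\dots,B_N$. They are independent of each other and of the $\xi_k$.

\emph{Step 1: only $N$ lines matter.} W.o.p.\ the $B_i$ oscillate by at most $w^{2/5}$ on $[0,2w]$. So does $h$, by the quadrangle inequality. Suppose that the maximum in (A1), for some $y\le2w$, uses an index $k>N$. The optimal path then visits line $N$ before $2w$. Keeping it on that line until $2w$ gives, for all $r>0$,
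\begin{equation}\label{deep}
h(2w+r)-h(2w)\ge\cA[(2w,N)\to(2w+r,1)]-CNw^{2/5}.
\end{equation}
Consider the scales $r=4^{-i}\in[w^{2/3},w^{1/2}]$. Their number is of order $\log(1/w)$.

The left side of \eqref{deep} is at most the increment of $Q(Cn,\cdot)$. For a Brownian motion, $2^iW(4^{-i})$ is a stationary Gaussian autoregressive sequence. So, for $b=b(q)$ large, with probability $1-O(w^q)$ the left side is at most $b\sqrt r$ on nine tenths of the scales. Likewise, $B_N(2w+r/4)-B_N(2w)\ge-b\sqrt r$ on nine tenths of them.

The values $\cA[(2w+r/4,N)\to(2w+r,1)]$ are independent. Each exceeds $3b\sqrt r$ with probability tending to $1$ as $N\to\infty$. For $N$ large, this contradicts \eqref{deep} with probability $1-O(w^q)$.

Hence $h=X_1$ on $[0,2w]$, where $X_N$ follows $B_N$, and $X_i$ follows $B_i$ with upward reflection off $X_{i+1}$.

\emph{Step 2: proof of (a).} Rescale so that $w=1$, and let $k$ be the original value of $\log(1/w)$. Choose equally spaced times $0=y_N<\dots<y_1=\frac14$. We show by downward induction that the law of the increments of $X_i$ on $[y_i,2]$ is at most a power of $k$ times Wiener measure, up to a negligible error.

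The gap $X_i-X_{i+1}$ at time $y_i$ is one of two quantities. The first is its value at $y_{i+1}$ plus the increment of $B_i-X_{i+1}$. This has a bounded density given $X_{i+1}$ and the later increments of $B_i$. The second is the largest increment of $B_i-X_{i+1}$ over intervals $[z,y_i]$ with $z\ge y_{i+1}$. Once $X_{i+1}$ is replaced by a Brownian motion, this is half-Gaussian and independent of the later increments.

We may therefore take the gap to be Lebesgue distributed and independent of two driving Brownian motions. If the gap exceeds $k$, no reflection occurs w.o.p. On $[0,k]$, Lebesgue measure is at most $Ck$ times the exponential law of mean $2k$. Giving $X_{i+1}$ the drift $1/k$ costs a bounded density w.o.p., and makes this exponential law stationary. By the Brownian Burke theorem \cite{OY}, $X_i$ is then a Brownian motion with drift $1/k$. This completes the induction and, as $q$ is arbitrary, proves the first assertion.

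For the second, place the origin of the sources at $x_1$, so that $Q(x_1,\cdot)=\cA_1$. The increments of $B_1$ on the right half of $I$ are independent of $X_1$ on the left half.

\emph{Step 3: proof of (b).} Return to the original units. Let $X'$ be the reflected system for $f'$, driven by the same lines. Then $e_i=X_i(w/2)-X_i'(w/2)$ satisfies $|e_i|\le\beta$.

The density bound of Step 2, applied at time $w/2$, shows that all the gaps of both systems exceed $w^{q+1}$ with probability $1-O(w^q)$. In that case, w.o.p.\ no reflection occurs during the next time $s=w^{3q+3}$.

Let $\varphi$ be the trapezoid equal to $1$ on $[w/2+s,2w]$ and to $0$ outside $[w/2,3w]$. Put $\cA_i'=\cA_i+e_i\varphi$ for $i\le N$, and leave the other lines unchanged. The system for $f'$ driven by $\cA'$ agrees with $X$ on $I$.

The $e_i$ are determined before time $w/2$. Under the bridge measure of (A2), this shift therefore has total variation cost at most $\beta w^{-C}$. It can affect non-intersection only if the minimum, over $[w/2,3w]$, of some gap between consecutive lines is within $2\beta$ of $0$. That minimum contains an independent Gaussian term of variance of order $w$, namely the coefficient of a Cameron--Martin direction which is constant on this interval. So this event also has probability at most $\beta w^{-C}$.

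Thus $\cA'$ can be coupled to agree with an Airy line ensemble with probability $1-O(w^q)$, and Step 1 applies to it. Finally, every last passage value changes by at most $2N\beta$. By (A1), the whole sheet changes by at most $4N\beta$, which gives the global bound.
\end{proof}

\end{document}
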